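\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb}

\DeclareMathOperator{\E}{\mathbb{E}}
\let\P\relax\DeclareMathOperator{\P}{\mathbb{P}}
\DeclareMathOperator{\Ent}{Ent}
\def\one{\mathbf{1}}
\def\A{\mathcal{A}}
\def\dd{\,\mathrm{d}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\title{Self-avoiding paths of every length on the hypercube}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider the hypercube $\{0,1\}^L$, with its $V=2^L$ sites, and let $c_n$ be
the number of self-avoiding paths of $n$ steps issued from a corner. We show
that, as $L\to\infty$ and uniformly over the whole range $0\le n<V$,
\[
\ln c_n=n\ln\mu-V\big[\rho+(1-\rho)\ln(1-\rho)\big]+o(1+n^2/V),\qquad\rho=n/V,
\]
where $\mu=L-1-O(1/L)$ is the connective constant. The hypercube thus obeys the
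birthday formula of the complete graph at every scale. The growth of $c_n$ had
been determined for $n\le V^p$ with $p<1/2$. We deduce the full phase diagram of
the self-avoiding walk at fugacity $(1+\epsilon)/\mu$. There is a critical
window $|\epsilon|\asymp V^{-1/2}$, in which the rescaled length has a truncated
Gaussian law, and above it the walk visits a fraction $\epsilon/(1+\epsilon)$ of
the sites. This proves the phase transition conjectured by Slade and identifies
all the constants. We also answer a question of Berestycki, Brunet and Shi on
the number of self-avoiding paths between opposite corners.
\end{abstract}

\section{Introduction}
\subsection{Definition of the model}

A path along which fitness increases cannot visit a genome twice. The
evolutionary trajectories available to a genome of $L$ biallelic loci are
therefore self-avoiding paths of the hypercube, and the first moment in
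accessibility percolation is a weighted count of them \cite{BBS}. We study these
paths for their own sake.
\begin{enumerate}
\item The hypercube is $Q_L=(\mathbb Z/2\mathbb Z)^L$. It has $V=2^L$ sites, and
a step adds one of the unit vectors $e_1,\dots,e_L$.
\item $c_n$ is the number of self-avoiding paths with $n$ steps starting at $0$.
It vanishes for $n\ge V$.
\item As in \cite{BBS}, $a_L$ is the number of self-avoiding paths from
$(0,\dots,0)$ to $(1,\dots,1)$, and $a_{L,p}$ counts those with $p$ backsteps,
that is, with $L+2p$ steps.
\item The \emph{self-avoiding walk with fugacity $z$} gives to each
self-avoiding path $\omega$ from $0$ the probability $z^{|\omega|}/\chi(z)$.
Here $|\omega|$ is the number of steps and $\chi(z)=\sum_nc_nz^n$ is the
susceptibility.
\item Following Slade \cite{Slade}, for $\lambda>0$ the critical point
$z(\lambda)$ is defined by $\chi(z(\lambda))=\lambda\sqrt V$. The
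\emph{connective constant} will be $\mu=1/z\big(\sqrt{\pi/2}\big)$.
\end{enumerate}

On the complete graph with $V$ sites, the number of self-avoiding paths with $n$
steps is $V^n\prod_{j\le n}(1-j/V)$. The logarithm of the product is close to
$-V\varphi(n/V)$, where
\begin{equation}
\varphi(\rho)=-\int_0^\rho\ln(1-u)\dd u=\rho+(1-\rho)\ln(1-\rho),
\qquad \frac{\rho^2}2\le\varphi(\rho)\le\rho^2 .
\end{equation}
The question is how much of this survives on a graph whose degree is only
$\log_2V$.

\subsection{Notations}
\begin{itemize}
\item $L$ is large throughout. The symbols $o$ and $O$ refer to $L\to\infty$ and
are uniform in the other variables, and $C$ denotes absolute constants.
\item $w_n=c_n/(L-1)^n$. This is non-increasing for $n\ge1$.
\item $n_1=VL^{-5/4}$. Paths are \emph{short} if $n\le n_1$ and \emph{long}
otherwise.
\item $P$ is the transition operator of simple random walk, and $p_j(x)$ is the
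probability that $j$ steps add up to $x$. Such steps use at most $(j-|x|)/2$
directions outside the support of $x$, where $|x|$ is the Hamming weight. Hence
\begin{equation}
p_j(x)\le C_jL^{-\lceil j/2\rceil}.\label{pj}
\end{equation}
\item $\Ent$ is the Shannon entropy, in natural units, and
$h_2(u)=-u\ln u-(1-u)\ln(1-u)$.
\end{itemize}

\subsection{Results of previous works}

Berestycki, Brunet and Shi \cite{BBS} estimated the numbers $a_{L,p}$ well
enough to obtain the exponential growth rate of the expected number of
accessible paths. Their conjectures on accessibility were then proved by
Martinsson \cite{Mar} and Li \cite{Li}. They also showed that
$c\le2^{-L}\ln a_L\le c'\ln L$, and asked for a better understanding of the
growth of $a_L$.

The most precise results on $c_n$ are those of Slade \cite{Slade}, who used the
lace expansion. For small $\lambda$ he proved that $c_n=O(z(\lambda)^{-n})$ for
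all $n$, and he found the asymptotics of $c_n$ for $n\le V^p$ with $p<1/2$. He
estimated the susceptibility and the expected length for $z\le z(\lambda)$, and
showed that $1/z(\lambda)=L-1-L^{-1}-4L^{-2}-\cdots$. By analogy with the
complete graph \cite{DGGNZ,SladeK}, he conjectured the following picture for
$z=z(\lambda)(1+\epsilon)$.
\begin{itemize}
\item $c_nz(\lambda)^n$ is asymptotically constant for $n\ll\sqrt V$, is of
order one for $n\asymp\sqrt V$, and tends to zero for $n\gg\sqrt V$, with a
dominant behaviour $e^{-\alpha n^2/V}$ around the window.
\item Throughout the window $|\epsilon|\asymp V^{-1/2}$, the susceptibility and
the expected length are of order $\sqrt V$.
\item In the dense phase $\epsilon\gg V^{-1/2}$, the susceptibility is
exponentially large and the expected length is of order
$V\epsilon/(1+\epsilon)$.
\end{itemize}
The parts of this picture not covered by his theorems are posed as an open
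problem in \cite[Section~1.4]{Slade}. The dilute phase of the weakly
self-avoiding walk on high-dimensional tori is treated in \cite{MS}. Dense
phases have been exhibited in planar domains \cite{DKY} and on graphs of large
girth \cite{Yadin}.

At the extreme value $n=V-1$ one is counting Gray codes \cite{PP,FS}. Feder and
Subi \cite{FS} placed the number of Hamiltonian cycles of $Q_L$ between
$(cL/\ln\ln L)^V$ and $((1+o(1))L/e)^V$.

\subsection{Our results}

A single formula holds for all lengths.

\begin{theorem}\label{thm1}
Uniformly in $0\le n\le V-1$,
\begin{equation}
\ln c_n=n\ln\mu-V\varphi(n/V)+o\big(1+n^2/V\big).\label{main}
\end{equation}
In particular,
\begin{itemize}
\item for $n=O(\sqrt V)$, one has $c_n\sim\mu^ne^{-n^2/2V}$;
\item for $\sqrt V\ll n\ll V$, one has $\ln(c_n/\mu^n)\sim-n^2/2V$;
\item for $n/V\to\rho\in(0,1]$, one has $c_n=L^ne^{-V\varphi(\rho)+o(V)}$.
\end{itemize}
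\end{theorem}

This determines the phase diagram. Let
$\Phi(\tau)=\int_0^\infty e^{\tau t-t^2/2}\dd t$.

\begin{theorem}\label{thm2}
Let $\omega$ be the self-avoiding walk with fugacity $z=(1+\epsilon)/\mu$, where
$\epsilon=\epsilon(L)>-1$.
\begin{itemize}
\item If $\epsilon\sqrt V\to-\infty$, then $\chi(z)\sim1/|\epsilon|$ and
$\E(|\omega|+1)\sim1/|\epsilon|$.
\item If $\epsilon\sqrt V\to\tau\in\mathbb R$, then
$\chi(z)\sim\Phi(\tau)\sqrt V$, and $|\omega|/\sqrt V$ converges in law, with
all its moments, to the density $e^{\tau t-t^2/2}/\Phi(\tau)$ on $[0,\infty)$.
\item If $\epsilon\sqrt V\to+\infty$, then
\[
\E\Big|\frac{1+\epsilon}{\epsilon}\,\frac{|\omega|}V-1\Big|\to0 .
\]
If moreover $\epsilon$ is bounded, then
$\ln\big(\chi(z)/\sqrt V\big)\sim V\big[\ln(1+\epsilon)-\frac\epsilon{1+\epsilon}\big]$.
\end{itemize}
\end{theorem}

By the second item, $\mu z(\lambda)=1+(\Phi^{-1}(\lambda)+o(1))/\sqrt V$ for
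every $\lambda>0$. So $\mu$ has the expansion found by Slade, and
Theorems~\ref{thm1} and~\ref{thm2} establish his picture for every $\lambda$,
with $\alpha=1/2$. The susceptibility is exponential in $V$ for fixed
$\epsilon>0$, and the exponent becomes $V\epsilon^2/2$ when $\epsilon\to0$.

For the paths between opposite corners we obtain the following.

\begin{theorem}\label{thm3}
Uniformly in $p$ such that $L^2\le L+2p\le n_1$, one has
$a_{L,p}\sim2c_{L+2p}/V$. Furthermore,
\[
\ln a_L=2^L\big(\ln L-1+o(1)\big).
\]
\end{theorem}

The proofs do not use the lace expansion. Short paths are treated in
Section~\ref{short} by a local lemma for the non-backtracking walk. That method
needs the density $n/V$ to be small compared with the inverse of the mixing
time. For long paths, Section~\ref{upper} gives an upper bound by an entropy
argument, and Section~\ref{lower} gives a matching lower bound by building many
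disjoint pieces and joining them. Theorems~\ref{thm1} and~\ref{thm2} are
concluded in Section~\ref{proof12}, and Theorem~\ref{thm3} in
Section~\ref{proof3}.

\section{Proof when the path is short}\label{short}

The aim of this section is the following estimate.

\begin{lemma}\label{lemshort}
There is a number $\mu_0=(L-1)(1-O(L^{-2}))$ such that, for $n\le n_1$,
\[
\ln c_n=n\ln\mu_0-\frac{n^2}{2V}+O\big(L^{-1/5}(1+n^2/V)\big).
\]
If also $n\ge L^2$, then each site $y\ne0$ with the parity of $n$ is the end
point of a fraction $(2+o(1))/V$ of the $c_n$ paths.
\end{lemma}

\subsection{Some remarks about the non-backtracking walk}

Let $X_0$ be a uniform even site, and let $\xi_0$ be an independent uniform
element of $\{1,\dots,L\}$. Choose $\xi_{t+1}$ uniformly among the values
different from $\xi_t$, and put $X_{t+1}=X_t+e_{\xi_{t+1}}$. Then
$Y_t=(X_t,\xi_t)$ is a Markov chain. At time $t$ it is uniform on the set
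$\Omega_t$ of the $VL/2$ pairs whose site has the parity of $t$. Let
$k=\lceil9L\ln L\rceil$.

\begin{lemma}\label{lemmix}
For $j\ge k$, $y\in\Omega_t$ and $y'\in\Omega_{t+j}$,
\[
\P(Y_{t+j}=y'\mid Y_t=y)=\frac2{VL}\big(1+O(L^{-2})\big).
\]
\end{lemma}

Let $\Pi$ be the orthogonal projection of $\mathbb R^L$ on the constants. The
transition matrix of $\xi$ is $M=\Pi-(I-\Pi)/(L-1)$. For
$S\subset\{1,\dots,L\}$, let $D_S$ be diagonal with entries $-1$ on $S$ and $1$
elsewhere. By Fourier inversion,
\[
\P(X_j-X_0=x,\ \xi_j=b\mid\xi_0=a)
=\frac1V\sum_S(-1)^{\sum_{i\in S}x_i}\big((MD_S)^j\big)_{ab}.
\]
When $x$ has the parity of $j$, the empty set and the full set contribute
$\frac2V(M^j)_{ab}=\frac2V\big(\frac1L+O((L-1)^{-j})\big)$. For the other sets,
let $s=\min(|S|,L-|S|)\ge1$. Then $\|\Pi D_S\Pi\|=1-2s/L$ and
$\|(I-\Pi)D_S\Pi\|\le2\sqrt{s/L}$, so that
\[
\|MD_SM\|\le1-\frac{2s}L+\frac{4\sqrt{s/L}}{L-1}+\frac1{(L-1)^2}\le1-\frac sL .
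\]
Hence $\|(MD_S)^j\|\le(1-s/L)^{\lfloor j/2\rfloor}\le L^{-4s}$. These terms add
up to at most $\frac2V[(1+L^{-4})^L-1]=O(L^{-3}/V)$, which proves
Lemma~\ref{lemmix}.

\medskip
For a finite set $J$ of positive indices, write
$\sigma(J)=\sum_{i\in J}e_{\xi_i}$. We shall use three facts.
\begin{itemize}
\item[(a)] Let $F$ be an event determined by the positions at a set $T$ of at
most four times. Let $G$ be determined by the positions at finitely many times,
all at distance at least $k$ from $T$. Then
$\P(F\cap G)=(1+O(L^{-2}))\P(F)\P(G)$.

Indeed, the times involved form at most nine runs, belonging alternately to $F$
and to $G$ and separated by gaps of at least $k$. By the Markov property and
Lemma~\ref{lemmix}, the joint law of $Y$ on any family of these runs is
$1+O(L^{-2})$ times the product of the laws on the single runs.

\item[(b)] If $J$ consists of $k$ consecutive indices, then
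$\P(\sigma(J)=y\mid\xi_i,\ i\notin J)\le3/V$ for all $y$.

Indeed, by Lemma~\ref{lemmix} this bound holds given the index preceding $J$ and
the last $\xi_i$ with $i\in J$. The later steps depend on the steps in $J$ only
through this last one.

\item[(c)] For all non-empty $J$ and all $y$,
$\P(\sigma(J)=y)\le CL^{-\lceil\min(|J|,20)/2\rceil}$.

Indeed, take $j=\min(|J|,20)$ indices of $J$ and condition on all the other
$\xi_i$. The $j$ remaining values are uniform on a set of at least $(L-2)^j$
sequences, and \eqref{pj} applies.
\end{itemize}
As the walk cannot return in fewer than four steps, (c) gives
\begin{equation}
\sum_{j=1}^{3k}j\P(X_j=X_0)=O(L^{-2}).\label{loops}
\end{equation}

\subsection{A local lemma}

For a finite set $E$ of pairs of distinct times, let $\A_E$ be the event that
$X_s\ne X_t$ for all $\{s,t\}\in E$. Call $E$ \emph{admissible} if all its times
are at most $n_1$, or if all its pairs satisfy $|t-s|\le3k$. Subsets of
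admissible sets are admissible. By \eqref{loops} and (b), an admissible set
satisfies
\begin{equation}
\max_t\sum_{s:\{s,t\}\in E}\P(X_s=X_t)=O(L^{-5/4}).\label{degree}
\end{equation}
The next lemma is modelled on the Lov\'asz local lemma \cite{EL} and on the
description of its conditioned law in \cite{HSS}, with mixing in place of
independence.

\begin{lemma}\label{lemlll}
If $E$ is admissible, then $\P(\A_E)>0$, and
$\P(F\mid\A_E)\le(1+L^{-1/5})\P(F)$ for every event $F$ determined by the
positions at no more than four times.
\end{lemma}

We argue by induction on $|E|$, the empty set being trivial. Let $T$ be a set of
at most four times. Let $W$ be the set of times at distance less than $k$ from
$T$, so that $|W|\le8k$, and let $E'$ consist of the pairs of $E$ which avoid
$W$. If $E'\ne E$, the induction hypothesis for $E'$ and \eqref{degree} give
\[
\P(\A_E\mid\A_{E'})\ge1-2\sum_{\{u,v\}\in E\setminus E'}\P(X_u=X_v)
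\ge1-O(L^{-1/4}\ln L).
\]
Taking for $T$ a pair of $E$ shows that $\P(\A_E)>0$. The bound is then also
true when $E'=E$. If $F$ is determined by the positions at the times of $T$,
then (a) gives
\[
\P(F\cap\A_E)\le\P(F\cap\A_{E'})\le(1+O(L^{-2}))\P(F)\P(\A_{E'}).
\]
Since $L^{-1/4}\ln L=o(L^{-1/5})$, the two displays complete the induction.

\medskip
For distant times there is a matching lower bound.

\begin{lemma}\label{lemtwo}
Let all the times of $E$ be at most $n_1$. Let $s+3k\le t\le n_1$ and let $y$
have the parity of $t-s$. If $y\ne0$ or $\{s,t\}\notin E$, then
\[
\P(X_t-X_s=y\mid\A_E)=\frac2V\big(1+O(L^{-1/5})\big).
\]
\end{lemma}

Let $F=\{X_t-X_s=y\}$. By Lemma~\ref{lemmix}, $\P(F)=\frac2V(1+O(L^{-2}))$, so
the upper bound follows from Lemma~\ref{lemlll}. Define $W$ and $E'$ as above
from $T=\{s,t\}$. By (a) and by Lemma~\ref{lemlll} applied to $E'$,
\[
\P(F\cap\A_E)\ge\P(\A_{E'})\Big[(1-O(L^{-2}))\P(F)
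-2\sum_{\{u,v\}\in E\setminus E'}\P(F,\ X_u=X_v)\Big].
\]
As $\P(\A_{E'})\ge\P(\A_E)$, it is enough to show that the sum is
$O(L^{-1/4}\ln L)/V$. By assumption the pair $\{s,t\}$ does not contribute. For
another pair $u<v$, consider the intervals of indices $I=(s,t]$ and $J=(u,v]$.
The event in question is $\{\sigma(I)=y,\ \sigma(J)=0\}$. Since $|I|\ge3k$, one
of the following cases occurs.
\begin{itemize}
\item $I\setminus J$ contains $k$ consecutive indices. By (b), the term is at
most $\frac3V\P(X_u=X_v)$. By \eqref{degree}, these terms add up to
$O(kL^{-5/4})/V$.
\item $I\cap J$ contains $k$ consecutive indices. The event implies
$\sigma(I\triangle J)=y$, so by (b) the term is at most
$\frac3V\P(\sigma(I\triangle J)=y)$. Here $I\triangle J$ is a union of two
intervals, of total size $j=|u-s|+|v-t|\ge1$. At most $4j$ pairs have a given
$j$, so by (c) the pairs with $j<2k$ contribute $O(1/L)/V$. When $j\ge2k$, (b)
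gives $\P(\sigma(I\triangle J)=y)\le3/V$. There are $O(kn_1)$ pairs in
$E\setminus E'$, so these contribute $O(kL^{-5/4})/V$.
\end{itemize}
This proves Lemma~\ref{lemtwo}.

\subsection{Adding the constraints}

Let $b_n$ count the paths of $n$ steps from $0$ which have no loop of length at
most $3k$. Clearly $b_{n+n'}\le b_nb_{n'}$, so $\mu_0=\lim b_n^{1/n}$ exists and
$\mu_0^n\le b_n$. By Lemma~\ref{lemlll} and \eqref{loops}, the ratio
$b_{n+1}/b_n$ lies between $(L-1)(1-O(L^{-2}))$ and $L-1$ for $n\ge1$. The same
is therefore true of $\mu_0$.

By the symmetry between directions, exactly $(1-1/L)b_nb_{n'}$ concatenations of
two such paths of lengths $n,n'\ge1$ do not backtrack at the junction. At most
$j$ pairs of times at distance $j$ straddle the junction. By Lemma~\ref{lemlll}
and \eqref{loops}, a fraction $1-O(L^{-2})$ of these concatenations is thus
counted by $b_{n+n'}$. So $(1-2/L)b_n$ is supermultiplicative, and
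\[
\mu_0^n\le b_n\le\mu_0^n/(1-2/L).
\]

Now let $n\le n_1$. To pass from $b_n$ to $c_n$, impose one at a time the
constraints $X_s\ne X_t$ with $t-s>3k$ and $t-s$ even. There are $n^2/4+O(kn)$
of them. By Lemma~\ref{lemtwo}, each multiplies the number of paths by
$1-\frac2V(1+O(L^{-1/5}))$. Hence
\[
\ln\frac{c_n}{b_n}=-\big(1+O(L^{-1/5})\big)\frac{n^2}{2V}+O(kn/V),
\]
and $kn/V=O(L^{-1/5})$. This is the first claim of Lemma~\ref{lemshort}. The
second is Lemma~\ref{lemtwo} with $s=0$, $t=n$ and all the constraints.

\section{Upper bound when the path is long}\label{upper}

Our goal here is:

\begin{lemma}\label{lemupper}
For $n_1\le n<V$, one has $\ln w_n\le-(1-o(1))V\varphi(n/V)$.
\end{lemma}

Let $m=L^3$. A \emph{block} is a directed self-avoiding path with $m$ sites,
starting anywhere. There are at most $e^{h_*}$ blocks, where
\begin{equation}
h_*=\ln\big(VL(L-1)^{m-2}\big),\qquad 0\le h_*-m\ln(L-1)\le L.\label{hstar}
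\end{equation}
We cut a path into blocks and reveal them in a random order, as Radhakrishnan
\cite{Rad} does with the rows of a permanent. The entropy lost at each stage is
a mutual information, as in correlation rounding \cite{RT}. We bound it from
below using the fact that two blocks are disjoint, whereas two independent
copies would sometimes meet.

\subsection{Two independent blocks}

\begin{lemma}\label{lemmeet}
Let $\nu$ be a law on the blocks contained in a set $U$, with entropy $h_*-mD$.
Two independent blocks of law $\nu$ intersect with probability at least
\[
\frac{m^2}{|U|}\Big(1-\frac{C(1+D)}{\ln L}\Big).
\]
\end{lemma}

Let $B=(x_1,\dots,x_m)$ have law $\nu$. For $t\ge2$ let
$q_t=\nu(x_t\mid x_1,\dots,x_{t-1})$, and call $t$ \emph{predictable} if
$q_t>L^{-9/10}$. We have
\[
\E\sum_{t=2}^m\ln(Lq_t)=(m-1)\ln L-\Ent(B)+\Ent(x_1)\le m(1+D).
\]
The negative part of $\ln(Lq_t)$ has mean at most $\E[1/(Lq_t)]\le1$. The
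expected number of predictable times is therefore at most $10m(2+D)/\ln L$.
Moreover, for $1\le\ell\le110$, $t>\ell$ and any site $y$, \eqref{pj} gives
\begin{equation}
\P\big(x_t=y,\text{ no time in }(t-\ell,t]\text{ is predictable}
\bigm|x_1,\dots,x_{t-\ell}\big)
\le L^{\ell/10}p_\ell(y-x_{t-\ell})\le CL^{-2\ell/5}.\label{spread}
\end{equation}

Call a time $t>110$ \emph{good} if no time in $(t-110,t]$ is predictable and
$|x_t-x_s|>40$ for all $s\le t-110$. This depends only on $x_1,\dots,x_t$. Let
$G(B)$ be the set of the $x_t$ with $t$ good. By \eqref{spread}, the probability
that the first condition holds and the second fails is at most
$m(L+1)^{40}CL^{-44}=O(1/L)$. Hence
\begin{equation}
\E|G(B)|\ge m\Big(1-\frac{C(1+D)}{\ln L}\Big).\label{good}
\end{equation}
By the second condition, a ball of radius $20$ contains at most $110$ sites of
$G(B)$.

Let $B'$ be an independent copy of $B$, and let $Z=|G(B)\cap G(B')|$. Condition
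on $B'$ and on $x_1,\dots,x_t$, and consider the good times $t'>t$ with
$x_{t'}\in G(B')$. If $t'-t<20$, at most $110$ sites of $G(B')$ are within
reach, and we use \eqref{spread} with $\ell=t'-t$. Otherwise we use
\eqref{spread} with $\ell=20$. The expected number of such $t'$ is thus at most
$CL^{-2/5}+Cm^2L^{-8}=O(L^{-2/5})$. It follows that
$\E\binom Z2=O(L^{-2/5})\E Z$, and
\[
\P(Z\ge1)\ge\E Z-\E\binom Z2\ge\big(1-O(L^{-2/5})\big)\E Z .
\]
Finally, $\E Z=\sum_{x\in U}\P(x\in G(B))^2\ge(\E|G(B)|)^2/|U|$ by the
Cauchy--Schwarz inequality. With \eqref{good}, this proves Lemma~\ref{lemmeet}.

\subsection{Revealing the blocks}

Let $Km\le V$. Take a uniform self-avoiding path from $0$ with $Km$ sites, cut
it into $K$ blocks, and list them as $B_1,\dots,B_K$ in an independent uniform
order. Define the deficits
\[
\delta_j=h_*-\Ent(B_{j+1}\mid B_1,\dots,B_j)\ge0,\qquad0\le j<K.
\]
Given the order, the list determines the path. Therefore
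\begin{equation}
\ln c_{Km-1}\le\Ent(B_1,\dots,B_K)=Kh_*-\sum_{j=0}^{K-1}\delta_j.\label{chain}
\end{equation}

Let $j\le K-2$. Given $B_1,\dots,B_j$, the blocks $B_{j+1}$ and $B_{j+2}$ have a
common law $\nu_j$, by exchangeability. This law is carried by a set of $V-jm$
sites, and its entropy has mean $h_*-\delta_j$. The difference
$\delta_{j+1}-\delta_j$ is the conditional mutual information of $B_{j+1}$ and
$B_{j+2}$. It is the mean relative entropy of their joint conditional law with
respect to $\nu_j\otimes\nu_j$. The joint law is carried by disjoint pairs, so
this relative entropy is at least
\[
-\ln(\nu_j\otimes\nu_j)(\text{disjoint})\ge(\nu_j\otimes\nu_j)(\text{intersect}).
\]
Thus $\delta_j$ is non-decreasing. Since the bound of Lemma~\ref{lemmeet} is
linear in $D$, we can average it and obtain
\[
\delta_{j+1}-\delta_j\ge\frac{m^2}{V-jm}\Big(1-\frac{C(1+\delta_j/m)}{\ln L}\Big).
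\]
If $j\ge1$ and $\delta_j\le m\sqrt{\ln L}$, the last factor is $1-o(1)$ at all
the earlier stages, and
\[
\delta_j\ge(1-o(1))\sum_{i<j}\frac{m^2}{V-im}
\ge-(1-o(1))\,m\ln\Big(1-\frac{(j-1)m}V\Big).
\]
Let $g(u)=\min\big(-\ln(1-u),\sqrt{\ln L}\big)$ for $u\in[0,1]$, and $g(u)=0$ for
$u<0$. In all cases we get $\delta_j\ge(1-o(1))\,m\,g((j-1)m/V)$. As $g$ is
non-decreasing, for $0\le J\le K$,
\begin{equation}
\sum_{j=J}^{K-1}\delta_j\ge(1-o(1))\,V\int_{Jm/V}^{Km/V}g(u)\dd u-2m\sqrt{\ln L}.
\label{deficit}
\end{equation}
Note that $\int_0^\rho g=(1-o(1))\varphi(\rho)$ uniformly in $\rho\in[0,1]$.

Now take $K=\lfloor(n+1)/m\rfloor$, so that $c_n\le L^mc_{Km-1}$. By
\eqref{hstar}, \eqref{chain} and \eqref{deficit} with $J=0$,
\[
\ln w_n\le-(1-o(1))V\varphi(n/V)+O(KL+m\ln L).
\]
The error is $O(n/L^2)$, whereas $V\varphi(n/V)\ge nL^{-5/4}/2$. This proves
Lemma~\ref{lemupper}.

\section{Lower bound when the path is long}\label{lower}

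We now prove the converse inequality.

\begin{lemma}\label{lemlower}
For $n_1\le n<V$, one has $\ln w_n\ge-(1+o(1))V\varphi(n/V)$.
\end{lemma}

We count families of disjoint blocks and then join the blocks into one path.
There are two ways of joining. The first gives up $O(\ln L)$ directions, which
is harmless when $n/V\ge L^{-4/5}$. The second uses the empty space around the
blocks and works at lower densities.

\subsection{Joining paths through the layers}

Let $d=\lceil3\log_2L\rceil$, $L'=L-d$ and $V'=2^{L'}$. A \emph{system} is a set
of disjoint directed self-avoiding paths in $Q_{L'}$, each with at least one
step.

\begin{lemma}\label{lemlayer}
Let $a\ge0$ and $\beta\le1/2$. Suppose that there are at least
$(L-1)^ve^{-aV'}$ systems which cover exactly $v$ sites and have at most
$\beta V'$ paths. Let $\ell=(2^d-2)v+2V'$. Then $Q_L$ has at least
\[
(L-1)^\ell\exp\big(-V[a+2h_2(\beta)+L^{-2}]\big)
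\]
cycles of length $\ell$ through $0$.
\end{lemma}

There are at most $e^{2h_2(\beta)V'}$ choices for the set $T_+$ of the first
sites of the paths together with the set $T_-$ of their last sites. Fix the most
frequent pair $(T_+,T_-)$, and keep only the systems which have it. The two sets
are disjoint.

Write $Q_L=Q_{L'}\times\{0,1\}\times Q_{d-1}$, and let $y_0=0,y_1,y_2,\dots$ be
a Hamiltonian path of $Q_{d-1}$. \emph{Floor} $j$ is the set
$Q_{L'}\times\{0,1\}\times\{y_j\}$. It consists of two layers, which are copies
of $Q_{L'}$. Its \emph{rung} at $x$ is the edge between $(x,0,y_j)$ and
$(x,1,y_j)$.

In floor $0$, draw a Hamiltonian cycle of the floor which uses every rung, by
zigzagging along a Hamiltonian cycle of $Q_{L'}$. In each of the $2^d-2$ layers
of the other floors, place any one of the systems we have kept. In these floors,
add the rungs at $T_+\cup T_-$. Each floor $j\ge1$ then carries disjoint cycles,
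and each cycle contains a rung at $T_+$ and a rung at $T_-$.

Let $T_j=T_+$ for odd $j$ and $T_j=T_-$ for even $j$. Suppose that floors
$0,\dots,j-1$ have been merged into one cycle which contains all the rungs of
floor $j-1$ at $T_j$. For each cycle of floor $j$, choose $x\in T_j$ whose rung
lies on that cycle. Remove the rungs at $x$ of floors $j-1$ and $j$, and insert
the two edges joining these floors at $x$. This merges the cycle into the large
one. Different cycles use different $x$, and the rungs of floor $j$ at $T_{j+1}$
are untouched. So the induction continues, and it ends with a single cycle of
length $\ell$ through $0$.

No edge inside a layer has been changed, and a system is determined by its edges
and $T_+$. Different choices of systems therefore give different cycles. Their
number is at least
\[
\big[(L-1)^ve^{-(a+2h_2(\beta))V'}\big]^{2^d-2}
\ge(L-1)^{\ell-2V'}e^{-(a+2h_2(\beta))V}.
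\]
Since $2V'\ln L\le V/L^2$, Lemma~\ref{lemlayer} follows.

\paragraph{The longest paths.}
As in \cite{PP,FS,Kri}, we start from a permanent. By the theorem of Egorychev
and Falikman \cite{Ego,Fal}, a doubly stochastic matrix of order $V'$ has
permanent at least $V'!/V'^{V'}\ge e^{-V'}$. So at least $(L'/e)^{V'}$
permutations of $Q_{L'}$ send every site to a neighbour.

Such a permutation with $j$ cycles is determined by the lexicographically first
site of each cycle, the lengths of the cycles, and the steps other than the last
one of each cycle. There are thus at most $4^{V'}L'^{\,V'-j}$ of them. With
$\beta=(\ln L)^{-1/2}$, it follows that at least $\frac12(L'/e)^{V'}$ of the
permutations have at most $\beta V'$ cycles. Deleting the last step of each
cycle turns them into distinct systems. We apply Lemma~\ref{lemlayer} with
$v=V'$ and $a=1+o(1)$. If $\mathcal H_L$ is the number of Hamiltonian cycles of
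$Q_L$, we get
\begin{equation}
\ln\mathcal H_L\ge V(\ln L-1-o(1)),\qquad\ln w_{V-1}\ge-V(1+o(1)).\label{ham}
\end{equation}

\subsection{Counting disjoint blocks}

Let $Z_K$ be the number of sequences of $K$ disjoint blocks in $Q_L$.

\begin{lemma}\label{lemgas}
If $\kappa=Km/V$ satisfies $L^{-5/4}\le\kappa\le1$, then
\[
\ln Z_K\ge Km\ln(L-1)-(1+o(1))V\varphi(\kappa).
\]
\end{lemma}

By passing to subsequences, we may assume that $\kappa$ is bounded away from
zero or that $\kappa\to0$.

\paragraph{Positive density.}
The bound \eqref{ham} forces the inequalities of Section~\ref{upper} to be
almost equalities. Run that argument with $K_0=\lfloor V/m\rfloor$ blocks. By
\eqref{hstar}, \eqref{chain}, \eqref{ham} and the monotonicity of $w_n$,
\[
\sum_{j<K_0}\delta_j\le K_0h_*-\ln c_{K_0m-1}\le V(1+o(1)).
\]
On the other hand, \eqref{deficit} gives
$\sum_{K\le j<K_0}\delta_j\ge V(1-\varphi(\kappa)-o(1))$. Subtracting, we obtain
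\[
\ln Z_K\ge\Ent(B_1,\dots,B_K)=Kh_*-\sum_{j<K}\delta_j
\ge Km\ln(L-1)-V(\varphi(\kappa)+o(1)),
\]
as required.

\paragraph{Vanishing density.}
We show that, for any set $A$ of $\alpha V$ sites with $\alpha\le1/10$, the
number of blocks which avoid $A$ is at least
\begin{equation}
(L-1)^m\exp\big(-m[\alpha+O(\alpha^2+L^{-3/2})]\big).\label{oneblock}
\end{equation}
Choosing the blocks one after the other then gives
$\ln Z_K\ge Km\ln(L-1)-V[\kappa^2/2+O(\kappa^3+\kappa L^{-3/2})]$. This is the
claim when $\kappa\to0$ and $\kappa\ge L^{-5/4}$.

The graph induced on $Q_L\setminus A$ has average degree at least
$\bar d=L(1-2\alpha)/(1-\alpha)\ge8L/9$. Deleting a site of degree less than
$L/3$ does not lower the average degree. So there is a subgraph with minimum
degree at least $L/3$ and average degree at least $\bar d$. On this subgraph,
run a non-backtracking walk $(X_t)$ for $M=\lceil m(1+\alpha+1/L)\rceil$ steps,
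starting with a uniform directed edge. Each of its steps is then a uniform
directed edge. As in Alon, Hoory and Linial \cite{AHL}, the convexity of
$u\ln(u-1)$ on $[2,\infty)$ gives
\[
\Ent(X)\ge(M-1)\frac{\sum_x\deg(x)\ln(\deg(x)-1)}{\sum_x\deg(x)}
\ge(M-1)\ln(\bar d-1).
\]

Erase the loops of $X$ in chronological order, and let $\Delta$ be the number of
erased steps. Then $\Delta\le\sum_{s<t}(t-s)\one\{X_s=X_t\}$. Every step has
conditional probability at most $4/L$. By \eqref{pj}, a loop of length $j\ge4$
at a given time has probability at most $CL^{-\lceil\min(j,20)/2\rceil}$, and
there are no shorter loops. Hence $\E\Delta=O(M/L^2)$. The walk is determined by
its loop-erasure, the indices of the erased steps and their directions. The last
two items have entropy at most
\[
Mh_2(\E\Delta/M)+\E\Delta\,\ln L=O(ML^{-2}\ln L).
\]

Let $N_\ell$ be the number of self-avoiding paths with $\ell$ steps which avoid
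$A$. Since $\ln(\bar d-1)=\ln(L-1)-\alpha+O(\alpha^2+L^{-2})$, we have shown that
for some $\ell\le M$,
\[
N_\ell\ge(L-1)^M\exp\big(-M[\alpha+O(\alpha^2+L^{-3/2})]\big).
\]
Comparing with $N_\ell\le e^L(L-1)^\ell$ gives
$M-\ell=O\big(m(\alpha+L^{-3/2})/\ln L\big)$, and therefore $\ell\ge m$. Then
$N_{m-1}\ge N_\ell(L-1)^{m-1-\ell}$, which gives \eqref{oneblock}. This
completes the proof of Lemma~\ref{lemgas}.

\subsection{Densities above $L^{-4/5}$}

Let $\rho=n/V\ge L^{-4/5}$. We use Lemma~\ref{lemgas} in dimension $L'$, where
blocks have $m'=L'^3$ sites. Put $K=\lceil(n+1)/(2^dm')\rceil$ and $v=Km'$. If
$v>V'$, then $\rho=1-o(1)$, and Lemma~\ref{lemlower} follows from \eqref{ham}
and $w_n\ge w_{V-1}$.

Otherwise $v/V'=\rho+O(m'/V')$. Forgetting the order of the blocks divides their
count by $K!\le e^{KL}$. Replacing $(L'-1)^v$ by $(L-1)^v$ costs a factor
$e^{O(vd/L)}$. So Lemma~\ref{lemlayer} applies with
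\[
a=(1+o(1))\varphi(\rho)+O(\rho\ln L/L),\qquad\beta=1/m'.
\]
The terms $\rho\ln L/L$, $h_2(\beta)$ and $L^{-2}$ are all $o(\rho^2)$. Each
cycle gives a self-avoiding path from $0$ with $\ell-1\ge2^dv-1\ge n$ steps.
Therefore $\ln w_n\ge\ln w_{\ell-1}\ge-(1+o(1))V\varphi(\rho)$.

\subsection{Densities below $L^{-4/5}$}

Let now $L^{-5/4}\le\rho=n/V\le L^{-4/5}$. Put $\gamma=L^{-1/20}$,
$K=\lceil(1+10\gamma)n/m\rceil$ and $N=Km$. Then $\kappa=N/V\sim\rho$.

\paragraph{Most sequences of blocks are sparse.}
Call a sequence of $K$ disjoint blocks \emph{sparse} if the set $A$ of its sites
satisfies $\|P\one_A\|^2\le L^{-7/10}N$, where $\|f\|^2=\sum_xf(x)^2$. We claim
that at least $Z_K/2$ sequences are sparse.

List the sites block after block as $x_1,\dots,x_N$, and let
$u_t=P^2\one_{\{x_1,\dots,x_{t-1}\}}(x_t)$. Then
$\|P\one_A\|^2=N/L+2\sum_tu_t$, and $0\le u_t\le1$. Discard the last two indices
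of each block, and split the others into two classes according to their parity.
If the sequence is not sparse, one class $\mathcal T$ satisfies
$\sum_{t\in\mathcal T}u_t\ge L^{-7/10}N/5$.

Now generate $x_1,\dots,x_N$ as $K$ independent simple random walks with uniform
starting points. For $t\in\mathcal T$, given $x_1,\dots,x_t$, the site $x_{t+2}$
belongs to $\{x_1,\dots,x_{t-1}\}$ with probability $u_t$. Since $e^u(1-u)\le1$,
successive conditioning gives
\[
\E\prod_{t\in\mathcal T}e^{u_t}\one\big\{x_{t+2}\notin\{x_1,\dots,x_{t-1}\}\big\}\le1 .
\]
Hence at most $2V^KL^N\exp(-L^{-7/10}N/5)$ sequences of disjoint blocks are not
sparse. By Lemma~\ref{lemgas}, $Z_K\ge(L-1)^Ne^{-2\kappa N}$. The claim follows,
because $KL$, $N/L$ and $\kappa N$ are all $o(L^{-7/10}N)$.

\paragraph{Finding a route.}
Fix a sparse sequence, and let $A'\supset A$ with $|A'\setminus A|\le3LK$. We
claim:
\begin{itemize}
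\item[($*$)] Any two disjoint sets $S,S'\subset A$ of at least $\gamma^2N$ sites
each are joined by a self-avoiding path of at most $3L$ steps whose inner sites
are outside $A'$.
\end{itemize}
Call $x$ \emph{crowded} if $P\one_{A'}(x)>1/100$ or $P^2\one_{A'}(x)>1/100$. We
have
\[
\|P^2\one_{A'}\|\le\|P\one_{A'}\|\le\|P\one_A\|+\sqrt{3LK}\le2\sqrt{L^{-7/10}N}.
\]
The number of crowded sites is therefore
$O(L^{-7/10}N)=o(\gamma^2N/\sqrt L)$.

By Harper's isoperimetric theorem \cite{Har}, there is an absolute constant
$c>0$ such that every set $R$ with $|R|\le V/2$ has at least $c|R|/\sqrt L$
neighbours outside $R$. Start from the uncrowded sites of $S$, which number at
least $\gamma^2N/2\ge V/L^2$, and repeatedly add all the uncrowded neighbours.
The size is multiplied by at least $1+c/(2\sqrt L)$ at each round until it
exceeds $V/2$. This takes $O(\sqrt L\ln L)$ rounds, and the same holds for $S'$.
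So there is a path $x_0,\dots,x_r$ of uncrowded sites from $S$ to $S'$, with
$1\le r\le L$.

This path may meet $A'$, so we shift it. For uncrowded $x$, let $\mathcal D(x)$
be the set of directions $i$ such that $x+e_i\notin A'$ and
$P\one_{A'}(x+e_i)\le1/4$. It misses at most $L/100+4L/100=L/20$ directions.
Choose successively $i_t\in\mathcal D(x_t)\cap\mathcal D(x_{t+1})$ for
$0\le t<r$, requiring for $t\ge1$ that $x_t+e_{i_{t-1}}+e_{i_t}\notin A'$. This
is possible, since at most $L/10+L/4$ directions are excluded. The path
\[
x_0,\quad x_0+e_{i_0},\quad x_1+e_{i_0},\quad x_1+e_{i_0}+e_{i_1},\quad
x_1+e_{i_1},\quad x_2+e_{i_1},\quad\dots,\quad x_r+e_{i_{r-1}},\quad x_r
\]
has $3r$ steps, and its inner sites are outside $A'$. Erasing its loops proves
($*$).

\paragraph{Joining the blocks.}
We use the depth-first search argument of Ben-Eliezer, Krivelevich and Sudakov
\cite{BKS}. The \emph{entrance} of a block is the set of its first
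$\lceil\gamma m\rceil$ sites, and its \emph{exit} is the set of its last
$\lceil\gamma m\rceil$ sites. A \emph{connector} is a self-avoiding path of at
most $3L$ steps from an exit to an entrance, whose inner sites avoid $A$ and all
the connectors drawn before.

Each block is unvisited, on a stack, or finished. At the start all are
unvisited. We repeat the following move.
\begin{itemize}
\item If the stack is empty, put an unvisited block on it.
\item Otherwise, if a connector leads from the top block to an unvisited block,
draw it and put that block on the stack.
\item Otherwise, remove the top block and declare it finished.
\end{itemize}
Each move lowers by one the number of unvisited blocks minus the number of
finished blocks. We stop when the two numbers are equal. At that time at most
$K$ connectors have been drawn. No new connector can lead from a finished block
to an unvisited one, since it would have been available when the former was
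finished. By ($*$), the common number is less than $\gamma K$.

The stack therefore holds at least $(1-2\gamma)K$ blocks. Following them and the
connectors between them gives a self-avoiding path $\Gamma$. It retains a
segment of each of these blocks, and its number of steps is
\[
\ell\ge(1-2\gamma)K(m-2\lceil\gamma m\rceil)\ge(1-5\gamma)N\ge n .
\]

\paragraph{Counting.}
We recover the sequence of blocks from $\Gamma$ as follows. For a block on the
stack, we give the position of its retained segment in $\Gamma$ and in the
block. For any other block, we give its first site. This makes at most $V^3$
choices per block. It remains to give the steps which were not retained, and
there are at most $N-\ell+3LK$ of them. Each has at most $L-1$ possible
directions, except that the first step of an unused block has $L\le2(L-1)$.
Hence
\[
\frac{Z_K}2\le\sum_{\ell=n}^{V-1}Vc_\ell\,(2V^3)^K(L-1)^{N-\ell+3LK}
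\le w_n(L-1)^Ne^{O(KL\ln L)}.
\]
Now $KL\ln L=NL^{-2}\ln L=o(V\rho^2)$. By Lemma~\ref{lemgas},
$\ln w_n\ge-(1+o(1))V\varphi(\rho)$. This completes the proof of
Lemma~\ref{lemlower}.

\section{Proof of Theorems~\ref{thm1} and~\ref{thm2}}\label{proof12}

For $n\le n_1$ one has $V\varphi(n/V)=(1+o(1))n^2/2V$. For $n\ge n_1$ one has
$n\ln(L-1)-n\ln\mu_0=O(n/L^2)=o(n^2/V)$. Lemmas~\ref{lemshort},
\ref{lemupper} and~\ref{lemlower} therefore give \eqref{main} with $\mu_0$ in
place of $\mu$.

We next show that Theorem~\ref{thm2} holds for any sequence $\mu$ which
satisfies \eqref{main}. For such a sequence,
\begin{equation}
c_n\le2\mu^ne^{-n^2/4V}\ \text{ for all }n,\qquad
c_n\sim\mu^ne^{-n^2/2V}\ \text{ for }n=O(\sqrt V).\label{dom}
\end{equation}

\paragraph{Below the window.}
For $i=0,1$ one has $\sum_n(n+1)^i(1+\epsilon)^n=|\epsilon|^{-1-i}$. The terms
with $n>T/|\epsilon|$ make up a fraction of this sum which tends to zero as
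$T\to\infty$, uniformly in $\epsilon\in(-1,0)$. For fixed $T$, the other terms
have $n=o(\sqrt V)$, so that $c_n\sim\mu^n$. With the bound in \eqref{dom}, this
gives $\sum_n(n+1)^ic_nz^n\sim|\epsilon|^{-1-i}$, which is the first item.

\paragraph{In the window.}
For $n=\lfloor t\sqrt V\rfloor$ one has $c_nz^n\to e^{\tau t-t^2/2}$. By
\eqref{dom} and dominated convergence, the Riemann sums
$V^{-1/2}\sum_nf(n/\sqrt V)c_nz^n$ converge to
$\int_0^\infty f(t)e^{\tau t-t^2/2}\dd t$ for every continuous $f$ of polynomial
growth. This is the second item.

\paragraph{Above the window.}
Assume first that $\epsilon$ is bounded. Let $r=\epsilon/(1+\epsilon)$, so that
$Vr^2\to\infty$, and let $\psi(u)=u\ln(1+\epsilon)-\varphi(u)$. Then
$\psi'(r)=0$, $\psi''(u)=-1/(1-u)\le-1$, and
$\psi(r)=\ln(1+\epsilon)-r\ge r^2/2$. With $u=n/V$, \eqref{main} reads
\[
c_nz^n=\exp\big(V\psi(u)+o(1+Vu^2)\big).
\]
The terms with $|u-r|\le V^{-1/2}$ show that
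$\chi(z)\ge\sqrt V\exp(V\psi(r)-o(Vr^2))$. Using $u^2\le2r^2+2(u-r)^2$, we also
have, for all $n$,
\[
c_nz^n\le\exp\big(V\psi(r)+o(Vr^2)-V(u-r)^2/4\big).
\]
Summing over $n$ gives $\ln(\chi(z)/\sqrt V)\sim V\psi(r)$. Moreover, for fixed
$\eta>0$, the lengths with $|u-r|>\eta r$ contribute at most
$CV^{-1/2}\exp\big(o(Vr^2)-\eta^2Vr^2/8\big)=o(r)$ to $\E\big||\omega|/V-r\big|$.
This proves the third item for bounded $\epsilon$. If $\epsilon\to\infty$, then
$\E|\omega|/V\to1$, because the expected length increases with $z$. The general
case follows by taking subsequences.

\paragraph{Identification of the constant.}
Apply the second item with $\mu_0$. The functions $\chi$ and $\Phi$ are strictly
increasing, and $\Phi(0)=\sqrt{\pi/2}$. The definition of $\mu$ therefore gives
$\mu/\mu_0=1+o(V^{-1/2})$. Since $n/\sqrt V\le1+n^2/V$, formula \eqref{main}
holds for $\mu$ as well, and both theorems are proved.

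\section{Proof of Theorem~\ref{thm3}}\label{proof3}

The statement on $a_{L,p}$ is the second claim of Lemma~\ref{lemshort} with
$y=(1,\dots,1)$. We turn to $a_L$.

\paragraph{Upper bound.}
By Theorem~\ref{thm1} and the bound $\mu\le L$,
\[
\ln a_L\le\ln\sum_nc_n\le V\max_{0\le u\le1}\big[u\ln L-\varphi(u)\big]+o(V).
\]
The maximum is attained at $u=1-1/L$ and equals $\ln L-1+1/L$.

\paragraph{Lower bound.}
All the edges of $Q_M$ are equivalent, so each lies on $2\mathcal H_M/M$
Hamiltonian cycles. Any two neighbours in $Q_M$ are thus joined by that many
Hamiltonian paths. With $d=\lceil3\log_2L\rceil$, consider the disjoint subcubes
\[
R_i=\{x:x_1=\dots=x_{i-1}=1,\ x_i=0\},\qquad1\le i\le d .
\]
Start at $0\in R_1$. On entering $R_i$ at a site $x$, follow any Hamiltonian
path of $R_i$ from $x$ to $x+e_L$, and then flip bit $i$. For $i<d$ this leads
into $R_{i+1}$. After $R_d$ the first $d$ bits are equal to $1$, and we go to
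$(1,\dots,1)$ along a shortest path. The result is self-avoiding. As $R_i$ has
dimension $L-i$, \eqref{ham} gives
\[
\ln a_L\ge\sum_{i=1}^d\ln\frac{2\mathcal H_{L-i}}{L-i}
\ge V(1-2^{-d})(\ln L-1-o(1))=V(\ln L-1-o(1)).
\]
This completes the proof of Theorem~\ref{thm3}.

\end{document}
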